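\documentclass[11pt]{article}
\usepackage[totalwidth=480pt,totalheight=680pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathcal R}
\newcommand{\J}{\mathcal J}
\newcommand{\one}{\mathbb I}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}

\title{Gravitation versus an ideal gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A piston of mass $M>1$ falls under constant gravity onto a semi-infinite one-dimensional ideal gas of unit masses at positive temperature. The dynamics is Newtonian and all recollisions are retained. For all values of the parameters, we prove that the piston has a deterministic terminal velocity, whose sign is that of pressure minus weight, and that its position satisfies a large deviation principle. The rate function is convex, has a unique zero and obeys the Gallavotti--Cohen symmetry. When the weight exceeds the pressure, we also prove that time averages of the velocity process converge to a stationary law.
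\end{abstract}

\noindent\textbf{Keywords and phrases:} Rayleigh piston, gravitation, recollisions, terminal velocity, large deviations, fluctuation theorem.

\medskip
\noindent\textbf{AMS 2020 subject classifications:} Primary 82C22; secondary 60F10, 60F15, 60K35.

\section{Introduction}

This article is about a heavy particle, called the piston, that is pulled down by gravitation and supported from below by an infinite ideal gas. Collisions are elastic, and there is no floor, no friction and no noise. Randomness enters only through the initial state. We ask whether the piston acquires a terminal velocity, whether the gas or gravitation prevails, and how unlikely other velocities are.

Fix a mass $M>1$, an acceleration $g>0$, a density $\rho>0$ and a temperature $\theta>0$. Let
\[
F(dv)=f(v)\,dv=\rho(2\pi\theta)^{-1/2}e^{-v^2/(2\theta)}\,dv .
\]
The gas consists of atoms of unit mass. Their initial positions and velocities $(x_j,v_j)$ form a Poisson process on $(-\infty,0)\times\RR$ with intensity $dx\,F(dv)$. Atoms move freely and pass through one another, which up to labels is the same as colliding elastically. The piston has position $S_t$ and right-continuous velocity $V_t$. We take $S_0=0$, and $V_0$ is a centered Gaussian variable with variance $\theta/M$, independent of the gas. Gravitation acts on the piston only, so that between collisions
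\[
dS_t=V_t\,dt,\qquad dV_t=-g\,dt .
\]
When an atom with velocity $v>V$ reaches the piston, the two velocities become
\begin{equation}\label{coll}
V'=\alpha V+\beta v,\qquad v'=V-\alpha(v-V),\qquad\text{where }\ \alpha=\frac{M-1}{M+1},\quad \beta=1-\alpha .
\end{equation}

Our starting point is the paper of Banerjee, Burdzy and Duarte \cite{BBD}, who added gravitation to a model of Knight \cite{K}. There a single Brownian particle plays the part of the gas, and momentum is transferred in proportion to local time. They proved a strong law for the position and found the stationary distribution. A version with finitely many Brownian particles was treated in \cite{BBE}. These systems are finite-dimensional Markov processes with explicit invariant laws. We ask the same questions with Newton's laws in place of the local time rule, and then both features are lost.

The mechanical model is a driven, one-sided Rayleigh gas. In equilibrium, a great deal is known about such systems. Holley \cite{H} derived the Ornstein--Uhlenbeck process in the limit of large mass, and diffusive bounds at fixed mass were proved in \cite{SS,ST}. When a wall confines the piston, the equilibrium flow has strong ergodic properties, also in the presence of a constant force \cite{BPPSS,B}.

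Out of equilibrium, the main obstacle is that an atom can hit the piston again after an arbitrarily long time. The closest earlier results use hypotheses that limit such recollisions. Boldrighini, Cosimi, Frigio and Nogueira \cite{BCFN} obtained a drift, a stationary state and an invariance principle for equal masses, when the atoms start at rest and sufficiently far apart. Related theorems hold when atoms have finite lifetimes \cite{PSV}, when some of them stick to the piston \cite{FGS}, or when they leave sideways in the plane \cite{BS}. For a body in a continuum of free particles, with initial velocity close to the terminal one, see \cite{CMP}. We know of no earlier proof that a terminal velocity exists in the model above for any $M>1$ and $Mg\ne\rho\theta$. Our results need no small or large parameter.

The proofs rest on a geometric observation. Fix a slope $s$ and consider a time at which $S_t-st$ is at its running minimum. At such a time, every atom that has been hit has velocity at most $s$, and the faster atoms still form a Poisson process. Hence the excursions of $S_t-st$ above its minimum depend on the past only through their initial velocities, however many recollisions they contain. The terminal velocity turns out to be the slope at which their mean duration becomes finite. To make this precise we must compare excursions with different initial velocities. There is no monotone coupling, and we use time reversal instead.

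Several ideas are borrowed from other settings. Ladder times and convex minorants belong to the fluctuation theory of random walks \cite{Sp}. The passage from a finite mean to an exponential tail has a well-known counterpart in percolation \cite{AN}. Lemma \ref{rev} is a finite-time fluctuation identity of the kind discussed in \cite{J}. The covering argument of the last section follows the pattern of Ornstein and Weiss \cite{OW}.

Section \ref{s:main} lists the theorems. Section \ref{s:exist} constructs the dynamics, and Section \ref{s:est} collects preliminary bounds. The excursions are analyzed in Section \ref{s:ren}. Sections \ref{s:lln}, \ref{s:ldp} and \ref{s:stat} treat the strong law, large deviations and the stationary distribution, in that order.

\section{Main results}\label{s:main}

The pressure of the gas is $\rho\theta$ and the weight of the piston is $Mg$. Let
\[
\gamma=\frac{\rho\theta-Mg}{\theta}.
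\]
Our first theorem gives the terminal velocity and decides which side wins.

\begin{thm}\label{t:lln}
There is a constant $u=u(M,g,\rho,\theta)$ such that, for every $\eps>0$, some $c,C>0$ and all $t\ge0$,
\begin{equation}\label{conc}
\PP\Big(\sup_{r\le t}|S_r-ur|>\eps t\Big)\le Ce^{-ct}.
\end{equation}
In particular, $S_t/t\to u$, a.s. The constant $u$ is continuous in $(g,\rho,\theta)$. It is negative if $Mg>\rho\theta$, zero if $Mg=\rho\theta$, and positive if $Mg<\rho\theta$.
\end{thm}

The second theorem describes the cost of moving at any other velocity. The quantity $\gamma S_t$ is the entropy produced by time $t$, so \eqref{GC} is a fluctuation theorem in the sense of Gallavotti and Cohen \cite{GC}.

\begin{thm}\label{t:ldp}
As $t\to\infty$, the variables $S_t/t$ satisfy a large deviation principle on $\RR$ with speed $t$ and a good rate function $I$. This function is finite and convex, its slopes lie in $[-\rho,Mg/\theta]$, and it vanishes only at $u$. Moreover,
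\begin{equation}\label{GC}
I(-x)=I(x)+\gamma x,\qquad x\in\RR .
\end{equation}
\end{thm}

When gravitation wins, as it does in \cite{BBD}, the falling piston also reaches a steady state.

\begin{thm}\label{t:stat}
Suppose that $Mg>\rho\theta$. There is a stationary process $(V^*_r)_{r\ge0}$ with $\EE V^*_0=u$ such that, for every $L>0$ and every bounded measurable function $\varphi$ of a path on $[0,L]$, a.s.,
\[
\lim_{t\to\infty}\frac1t\int_0^t\varphi\big((V_{r+h})_{0\le h\le L}\big)\,dr=\EE\,\varphi\big((V^*_h)_{0\le h\le L}\big).
\]
\end{thm}

\begin{remark}
A piston forced to move at constant velocity $s$ hits each atom at most once and feels the mean force $2\int((v-s)^+)^2F(dv)$. This decreases in $s$ and equals $\rho\theta$ at $s=0$, which suggests the sign rule in Theorem \ref{t:lln}. The calculation ignores velocity fluctuations and recollisions, and we will not use it.
\end{remark}

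\begin{remark}
We do not prove a central limit theorem for $S_t-ut$. We also leave open Theorem \ref{t:stat} for $Mg\le\rho\theta$.
\end{remark}

The letters $c$ and $C$ stand for positive constants that may differ from one occurrence to the next. We write $\PP_w$ for the law given $V_0=w$, and
\[
\tau_s=\inf\{t>0:S_t\le st\}.
\]
Events indexed by $t$ are \emph{exponentially unlikely} if their probabilities are at most $Ce^{-ct}$.

\section{Existence of the process and time reversal}\label{s:exist}

Since $M>1$, every collision satisfies
\begin{equation}\label{order}
v'<V<V'<v .
\end{equation}
Thus $V$ jumps only upwards, and the velocity of an atom never increases.

\begin{lem}
Almost surely, the evolution is uniquely defined for all times. Every bounded time interval contains finitely many collisions, and each involves a single atom.
\end{lem}

\begin{proof}
As long as the evolution is defined, $S_r\ge V_0r-gr^2/2$. Only finitely many atoms can reach this parabola in a bounded time, so it is enough to consider finite systems. Between collisions, the distance from an atom to the piston is strictly concave in time. Hence collisions are transversal, and the flow through finitely many of them is smooth and preserves Lebesgue measure. States with two atoms at the piston have codimension two, so they are reached only from a null set.

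Suppose that collisions accumulate at a time $t_*$. By \eqref{order}, $V$ is bounded above, so its jumps are summable and all velocities have limits at $t_*$. The atoms hit infinitely often have the same limiting position and velocity as the piston. Let $Y$ and $U$ be the position and velocity of the center of mass of these atoms and the piston. Near $t_*$ no other atom is hit, so
\[
\tfrac M2(V-U)^2+\tfrac12\sum(v_j-U)^2+Mg(S-Y)
\]
is constant there, the sum being over these atoms. Its terms are non-negative and tend to zero, so they vanish near $t_*$. This is incompatible with a collision.
\end{proof}

Let $Z_t$ consist of $V_t$ and the configuration of atoms at time $t$, with positions measured from $S_t$. Let $\wh Z_t$ be the same state with all velocities reversed. On $[0,t]$, the piston path generated by $\wh Z_t$ is $r\mapsto S_{t-r}-S_t$.

\begin{lem}\label{rev}
For $t\ge0$ and every measurable $\Phi\ge0$,
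\[
\EE\big[\Phi(\wh Z_t)e^{-\gamma S_t}\big]=\EE\big[\Phi(Z_t)e^{-\gamma S_t}\big]=\EE\,\Phi(Z_0).
\]
\end{lem}

\begin{proof}
Given a path $S$ on $[0,t]$, the lines $x+vr$ with $x<0$ that meet it have total intensity
\[
\Lambda=\int\max_{r\le t}(vr-S_r)\,F(dv).
\]
By the multivariate Mecke formula \cite[Ch.~4]{LP}, the joint law of $V_0$ and the atoms hit by time $t$, on the event that there are $n$ of them, is
\begin{equation}\label{weight}
\frac{(M/(2\pi\theta))^{1/2}}{n!}\;e^{-\Lambda}\,e^{-MV_0^2/(2\theta)}\,dV_0\prod_{j\le n}f(v_j)\,dx_j\,dv_j .
\end{equation}
Here $S$ is the path of the finite system, and we restrict to data for which all $n$ atoms are hit. The remaining atoms form a Poisson process on the lines that stay below $S$.

The map $Z_0\mapsto\wh Z_t$ is an involution. It preserves Lebesgue measure on the finite system and, as $F$ is symmetric, the conditional law of the remaining atoms. It lowers the kinetic energy of the finite system by $MgS_t$, and it replaces $\Lambda$ by $\Lambda+\rho S_t$. So it multiplies the density in \eqref{weight} by $e^{-\gamma S_t}$. This proves the identity for $\wh Z_t$. The other one follows because $\wh Z_0$ and $Z_0$ have the same law.
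\end{proof}

\section{Hitting time estimates}\label{s:est}

The first lemma bounds the probability of reaching a distant level quickly.

\begin{lem}\label{hit}
(i) For $0<\lambda<\rho$ there is $C$ such that, for all $t,y\ge0$,
\[
\PP(S_r\le -y\text{ for some }r\le t)\le Ce^{Ct-\lambda y}.
\]
(ii) For $0<\lambda<Mg/\theta$ and $s\in\RR$ there is $C$ such that, for all $t,y\ge0$,
\[
\PP(S_r\ge y\text{ for some }r\le t\wedge\tau_s)\le Ce^{Ct-\lambda y}.
\]
\end{lem}

\begin{proof}
(i) Suppose that $S$ first reaches $-y$ at time $r\le t$, and let $K>0$. The atoms hit by then started in $\Gamma=\{x\ge-y-v^+t\}$. An atom that started above $-y+Kt$ has velocity at most $-K$ at time $r$, because its velocity never increases. Conservation of energy gives, in terms of the initial data,
\[
0\le 2Mgy+MV_0^2+\sum_{(x_j,v_j)\in\Gamma}\big(v_j^2-K^2\one\{x_j>-y+Kt\}\big).
\]
By the exponential Chebyshev inequality with parameter $a<1/(2\theta)$, this has probability at most
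\[
C\exp\Big(2aMgy+(y-Kt)^+\!\int(e^{a(v^2-K^2)}-1)F(dv)+t\!\int(K+v^+)e^{av^2}F(dv)\Big).
\]
Take $a$ small and then $K$ large.

(ii) The atoms hit before $t\wedge\tau_s$ started in $\{x\ge-(v-s)^+t\}$. On the event in question, $2Mgy\le MV_0^2+\sum v_j^2$, with the sum over that set. Apply the same inequality with $a=\lambda/(2Mg)$.
\end{proof}

\begin{lem}\label{good}
Let $L>0$.

(i) There are a constant $B$ and events $G_t$, $t\ge1$, with $\PP(G_t^c)\le e^{-Lt}$, such that on $G_t$ at most $Bt$ atoms are hit by time $t$, and $|S_r|\le Bt$ and $V_r^2\le Bt$ for all $r\le t$.

(ii) For each $\eps>0$ there is a neighborhood of $(\rho,\theta)$ with the following property. If $\PP'$ and $\PP''$ have density and temperature in this neighborhood, $t\ge1$, and $A$ depends on the path up to time $t$, then
$\PP'(A)\le e^{\eps t}\PP''(A)+e^{-Lt}$.
\end{lem}

\begin{proof}
Let $\Gamma_t=\{x\ge-(B_0+v^+)t\}$ and
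\[
G_t=\Big\{\min_{r\le t}S_r>-B_0t,\quad MV_0^2+\sum_{(x_j,v_j)\in\Gamma_t}(1+v_j^2)\le B_1t\Big\}.
\]
By Lemma \ref{hit}(i) and the exponential Chebyshev inequality, $\PP(G_t^c)\le e^{-Lt}$ if $B_0$ and then $B_1$ are large. They can be chosen locally uniformly in $(\rho,\theta)$. On $G_t$ only atoms from $\Gamma_t$ are hit, and (i) follows from conservation of energy.

The event $A\cap G_t$ is determined by $V_0$ and the atoms in $\Gamma_t$. On $G_t$, the logarithm of the likelihood ratio of these data under $\PP'$ and $\PP''$ is at most $Ct$ times the distance between the parameters. This gives (ii).
\end{proof}

Unless we say otherwise, $G_t$ and $B$ correspond to $L=1$. The last estimate of this section is deterministic.

\begin{lem}\label{cross}
If $n$ distinct atoms are hit during a time interval, then the time that $V$ spends in $[a,a+\eta]$ during this interval is at most $(n+1)\eta/g$.
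\end{lem}

\begin{proof}
By \eqref{order}, when $V$ jumps over a level, the velocity of the atom crosses that level downwards. Each atom can do this only once. So $V$ crosses each level downwards at most $n+1$ times, and it does so at rate $g$.
\end{proof}

\section{Renewal times}\label{s:ren}

Fix a slope $s$. All constants in this section are uniform for $s$ in a bounded set. The set of \emph{$s$-records} is
\[
\R_s=\{t\ge0:\ S_t-st\le S_r-sr\text{ for all }r\le t\}.
\]
It is closed and increases with $s$. The components of its complement are called \emph{$s$-flights}. We call the beginning of a flight a \emph{launch} if it is not time $0$, and the end of a flight a \emph{landing}. Put
\[
X_t=s-V_t,\qquad R_t=\int_0^t\one_{\R_s}(r)\,dr,\qquad D_t=-\min_{r\le t}(S_r-sr)=\int_0^tX_r\,dR_r .
\]

An atom is \emph{fresh} until it is first hit, and this first collision is also called fresh. Let $\F_t$ be generated by $V_0$ and the atoms hit by time $t$. The set of lines that have met the path by time $t$ increases with $t$ and is determined by $V_0$ and the atoms it contains. We can therefore use the stopping set property of Poisson processes \cite{Z}: given $\F_T$, for a finite stopping time $T$, the fresh atoms form a Poisson process with intensity $dx\,F(dv)$ on
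\begin{equation}\label{freshset}
\{(x,v):\ x+vr<S_r\text{ for all }r\le T\}.
\end{equation}
In particular, fresh collisions have an intensity in time, and a.s.\ none occurs at a given predictable time.

\begin{lem}\label{flight}
(i) On $\R_s$, collisions with atoms of velocity $v>s$ are fresh and have intensity $(v-V)F(dv)$. Every launch is a collision of this kind.

(ii) If a finite stopping time $T$ is a launch then, given $\F_T$, the atoms faster than $s$, seen from the piston, form a Poisson process with intensity $dx\,F(dv)$ on $(-\infty,0)\times(s,\infty)$. The flight has the law of $(S_r)_{r\le\tau_s}$ under $\PP_{V_T}$.
\end{lem}

\begin{proof}
Let $t\in\R_s$. An atom last hit at time $r<t$ has moved from $S_r$ to a point not above $S_t$, so its velocity is at most $(S_t-S_r)/(t-r)\le s$. On the other hand, a line of slope $v>s$ passing below $(t,S_t)$ lies below the whole past path, so it belongs to the set \eqref{freshset}. This gives the intensity and the Poisson law.

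At a launch $T$ we have $V_{T-}\le s<V_T$. By \eqref{order}, the atom arrives with velocity above $s$ and leaves with velocity below $s$. Atoms with velocity at most $s$ cannot rise above the line $S_T+s(r-T)$, so they take no part in the flight.
\end{proof}

By \eqref{coll}, launches with initial velocity $w>s$ have intensity $k(V,dw)\,dR$, where
\[
k(V,dw)=\beta^{-2}(w-V)\,f\big((w-\alpha V)/\beta\big)\,dw .
\]
Since $\beta^{-2}=(M+1)^2/4>M$, we can fix $\kappa$ with $M<2\theta\kappa<\beta^{-2}$. Let $\nu(dw)=e^{-\kappa w^2}dw$. This measure is bounded by a multiple of the law of $V_0$. Writing $w-\alpha V=(w-\alpha s)+\alpha X$, we get
\begin{align}
k(V,dw)&\le C\,\nu(dw) &&\text{for }X\ge0,\ w>s,\label{kup}\\
k(V,dw)&\ge c_K\,(w-s+X)\,dw &&\text{for }0\le X\le K,\ s<w\le s+K.\label{klow}
\end{align}
Define
\[
q_s(x)=\int\PP_w(\tau_s>x)\,\nu(dw),\qquad m_s=\int_0^\infty q_s(x)\,dx\in(0,\infty].
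\]
Both are non-increasing in $s$.

If time is measured by the clock $R$, the launched flights form a marked point process with intensity $\int k(V,dw)\PP_w(\cdot)$, stopped if an infinite flight occurs. By \eqref{kup}, flights longer than $x$ have intensity at most $Cq_s(x)$. We will use the following standard bound. If $\Sigma$ is a sum of $[0,1]$-valued marks of a point process and $\Sigma^p$ is its continuous compensator then, at any finite stopping time,
\begin{equation}\label{expo}
\EE\exp(\Sigma^p/2-\Sigma)\le1 .
\end{equation}
This follows from the exponential supermartingale and the inequality $1-e^{-z}\ge z/2$ on $[0,1]$.

The next lemma says that old atoms cannot prevent a new launch.

\begin{lem}\label{launch}
For each $K>0$ there are $c,C$ with the following property. Let $T\in\R_s$ be a finite stopping time with $V_T\le s$, and let $T'$ be the next launch. Then, on $s<w\le s+K$,
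\[
\PP\big(T'\le T+2,\ D_{T'}-D_T\le C\log(2+X_T),\ V_{T'}\in dw\mid\F_T\big)\ge c\,(w-s)\,dw .
\]
\end{lem}

\begin{proof}
Let $b_0$ be large and $\sigma=\inf\{t\ge T:X_t\le b_0\}$. Before $\sigma$, fresh collisions with $v\in(s,s+1)$ have rate at least $cX$, and each replaces $X$ by a value at most $\alpha X$. All other collisions decrease $X$, and between collisions $X$ grows at rate $g$.

Hence, before $\sigma$, the process $1/(X\vee\alpha b_0)$ has drift at least $c\beta/\alpha-g/b_0^2\ge c'$. It is bounded by $1/(\alpha b_0)$. Similarly, $\log(X\vee\alpha b_0)$ has drift at most $-c'X$. Optional stopping gives
\begin{equation}\label{brake}
\EE(\sigma-T\mid\F_T)\le C/b_0,\qquad \EE(D_\sigma-D_T\mid\F_T)\le C\log(2+X_T).
\end{equation}
By \eqref{kup}, the probability of a launch in $(T,\sigma]$ is at most $C/b_0$. So with probability at least $1/2$ there is no such launch, $\sigma\le T+1$, and $D_\sigma-D_T\le C'\log(2+X_T)$. During the next unit of time, and before $T'$, we have $X\le b_0+g$. The claim now follows from \eqref{kup} and \eqref{klow}.
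\end{proof}

We now compare different initial velocities. A flight with a moderate initial velocity can imitate any other flight, at essentially the Maxwellian cost.

\begin{lem}\label{imit}
There are $b,C$ such that, for every set of states $A\subset\{V>s\}$ determined by the piston velocity and the atoms faster than $s$,
\[
\PP\big(V_0\le s+b,\ V>s\text{ on }[0,1],\ Z_1\in A\big)\ge\EE\big[\one_A(Z_0)\,e^{-C(1+|V_0|)}\big].
\]
Consequently,
\begin{equation}\label{compare}
q_s(x)\le C\int_s^{s+b}\PP_w(\tau_s>x)\,dw,\qquad x\ge0 .
\end{equation}
\end{lem}

\begin{proof}
Let $\bar s=-s$. Run the evolution from $\wh Z_0$, and in this evolution put $X=\bar s-V$. Let $E$ be the set of states $Z_0$ for which $X>0$ on $[0,1]$ and $X_1\le b$. Then, a.s.,
\[
\{Z_1\in E\}=\{V>s\text{ on }[0,1],\ V_0\le s+b\}.
\]
On this event $s\le S_1\le V_1+g$. Lemma \ref{rev} therefore gives
\[
\PP(Z_1\in A\cap E)\ge\EE\big[\one_{A\cap E}(Z_0)\,e^{-|\gamma|(|s|+|V_0|+g)}\big].
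\]
Let $\G$ be generated by $V_0$ and the atoms of $Z_0$ that are faster than $s$. It remains to show that $\PP(Z_0\in E\mid\G)\ge e^{-C(1+|V_0|)}$ when $V_0>s$.

In the reversed evolution, $\G$ fixes the atoms slower than $\bar s$. The faster ones remain Poisson, so Lemma \ref{flight} holds conditionally on $\G$ for the slope $\bar s$. Until $X$ ceases to be positive, every time is an $\bar s$-record. Take $b_0>\beta/\alpha$. Call a collision forbidden if $v\ge\bar s+1$, or if $v>\bar s$ and $X\le b_0$. A collision replaces $X$ by $\alpha X-\beta(v-\bar s)$, so all other collisions keep $X$ positive.

On $[0,1]$ we have $X\le X_0+g$, so forbidden collisions have rate at most $C(1+|V_0|)$. Let $\widetilde\PP$ be the law obtained by setting this rate to zero. The original law, restricted to the event that no forbidden collision occurs, has density at least $e^{-C(1+|V_0|)}$ with respect to $\widetilde\PP$. The proof of the first bound in \eqref{brake} used only permitted collisions. So, for large $b_0$, the process $X$ enters $(0,b_0]$ by time $1$ with $\widetilde\PP$-probability at least $1/2$. This proves the claim with $b=b_0+g$.

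For \eqref{compare}, take $A=\{\tau_s>x\}$. If $Z_1\in A\cap E$ then $\tau_s>x$. Finally, $e^{-\kappa w^2}\le C'e^{-Mw^2/(2\theta)-C|w|}$.
\end{proof}

\section{The Strong Law of Large Numbers}\label{s:lln}

We treat the cases $m_s=\infty$ and $m_s<\infty$ in turn.

\begin{lem}\label{infinite}
If $m_s=\infty$ then $\{D_t>\eps t\}$ is exponentially unlikely for every $\eps>0$.
\end{lem}

\begin{proof}
Let $\eta\in(0,1)$. Write $D_t=D^1+D^2+D^3$ by splitting the integral $\int_0^tX\,dR$ according to whether $X<\eta$, $\eta\le X\le1/\eta$ or $X>1/\eta$. Clearly $D^1\le\eta t$.

Let $N$ count the collisions with $v>s$ that occur by time $t$ at records with $X>1/\eta$. Its compensator is at least $cD^3$. Each of these collisions raises $V$ by at least $\beta/\eta$. On $G_t$, the jumps of $V$ add up to $gt+V_t-V_0\le Ct$, so $N\le C\eta t$. By \eqref{expo}, the event $\{D^3>C'\eta t\}$ is exponentially unlikely, with $C'$ independent of $\eta$.

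Let $\Sigma$ be the sum of the durations of the flights launched by time $t$, each truncated at $n$. Flights are disjoint, so $\Sigma\le t+n$. By \eqref{klow} and \eqref{compare}, its compensator in the clock $R$ is at least $2a_nD^2$, where
\[
a_n=c_\eta\int_0^nq_s(x)\,dx .
\]
Applying \eqref{expo} to $\Sigma/n$, we obtain $\PP(a_nD^2>2t+n)\le e^{-t/n}$. Since $a_n\to\infty$, it remains to take $\eta$ small and then $n$ large.
\end{proof}

\begin{lem}\label{finite}
If $m_{s_0}<\infty$ then there is $\delta>0$ such that $\{\tau_s>t\}$ is exponentially unlikely for every $s\ge s_0-\delta$.
\end{lem}

\begin{proof}
Call $s$ good if $\{\tau_s>t\}$ is exponentially unlikely. Then all larger slopes are good, and $q_s$ decays exponentially. Any $s_1>B\vee s_0$ is good, by Lemma \ref{good}. It is enough to find one $\delta>0$ such that $s-\delta$ is good whenever $s\in[s_0,s_1]$ is good.

Fix such an $s$, and let $W_a$ be the total duration of the flights launched while $R\le a$. For small $\lambda>0$, depending on $s$,
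\[
\EE e^{\lambda W_a}\le\exp\Big(Ca\int_0^\infty\lambda e^{\lambda x}q_s(x)\,dx\Big)\le\exp\big(\lambda a(Cm_{s_0}+1)\big).
\]
So $\PP(W_a>(Cm_{s_0}+2)a)\le e^{-\lambda a}$. Put $h=1/(2Cm_{s_0}+6)$. Since $t\le\tau_s+R_t+W_{R_t}$, the event $\{R_t\le ht\}$ is exponentially unlikely.

By Lemma \ref{cross}, there is $\eta>0$, depending only on $h,B,g$, such that on $G_t$ the time spent with $0\le X\le\eta$ is at most $ht/2$. Thus $D_t\ge\delta t$ outside an exponentially unlikely event, where $\delta=\eta h/2$. This inequality implies $\tau_{s-\delta}\le t$, and $\delta$ does not depend on $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lln}]
Define
\[
u=\inf\{s:m_s<\infty\}.
\]
Slopes above $B$ are good, so $u<\infty$. Let $s>u$ and $\eps,\eps'>0$. The probability that there is an $s$-flight starting at time $0$ and rising more than $\eps t$ above its line is at most
\[
\PP(\tau_s>\eps't)+\PP\big(S_r\ge(\eps-|s|\eps')t\text{ for some }r\le\eps't\wedge\tau_s\big).
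\]
For small $\eps'$ this decays exponentially, by Lemmas \ref{finite} and \ref{hit}(ii). By \eqref{kup}, the expected number of such flights launched by time $t$ is at most $Ct$ times as large. Every flight starts at a time $r$ with $S_r\le sr$. Hence $\{\sup_{r\le t}(S_r-sr)>\eps t\}$ is exponentially unlikely. In view of Lemma \ref{good}, this also shows that $u>-\infty$. For $s<u$, Lemma \ref{infinite} gives the matching lower bound. This proves \eqref{conc}, and the strong law follows by the Borel--Cantelli lemma.

By Lemma \ref{good}(ii), the event $\{|S_t-ut|>\eps t\}$ remains exponentially unlikely for nearby $(\rho,\theta)$. So $u$ is continuous in $(\rho,\theta)$. The scaling $S_t\mapsto\lambda S_{t/\lambda}$ preserves $u$ and replaces $(g,\rho)$ by $(g/\lambda,\rho/\lambda)$, which gives joint continuity in $(g,\rho,\theta)$.

We turn to the sign. Lemma \ref{rev} gives $\EE e^{-\gamma S_t}=1$, so $\gamma u\ge0$ by Fatou's lemma. If $\gamma=0$, the same lemma shows that $S_t$ is symmetric, so $u=0$. Suppose, for a contradiction, that $\gamma\ne0$ and $u=0$.

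Let $\Pi$ be the total initial momentum of the piston and the atoms hit by time $t$. Their final momentum is $\Pi-Mgt$. So the same quantity for the evolution started from $\wh Z_t$ is $\wh\Pi=Mgt-\Pi$. At least one of $\Pi,\wh\Pi$ therefore differs from $\rho\theta t/2$ by $\delta t$ or more, where $\delta=\theta|\gamma|/2$.

Let $W$ be the sum of $v_j$ over the atoms with $x_j+v_j^+t>0$. It is a compound Poisson variable with mean $\rho\theta t/2$. If $\sup_{r\le t}|S_r|\le\eps_0t$, then
\[
|\Pi-W|\le M|V_0|+\sum_j|v_j|\,\one\{|x_j+v_j^+t|\le\eps_0t\}.
\]
By Chernoff bounds, we can fix $\eps_0$ so small that
\[
\PP\Big(\sup_{r\le t}|S_r|\le\eps_0t,\ |\Pi-\rho\theta t/2|\ge\delta t\Big)\le Ce^{-ct}.
\]
Apply this also to $\wh\Pi$, using Lemma \ref{rev}. For $\eps\le\eps_0/2$ we obtain
\[
\PP\Big(\sup_{r\le t}|S_r|\le\eps t\Big)\le C\big(1+e^{|\gamma|\eps t}\big)e^{-ct}.
\]
For small $\eps$ the right side tends to zero, which contradicts $u=0$.
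\end{proof}

Lemma \ref{finite} shows that $m_u=\infty$. As $s\downarrow u$ we have $\tau_s\uparrow\tau_u$, and therefore
\begin{equation}\label{blow}
\lim_{s\downarrow u}m_s=\infty .
\end{equation}

\section{Large deviations}\label{s:ldp}

Define
\[
I(x)=-\lim_{\delta\downarrow0}\limsup_{t\to\infty}\frac1t\log\PP(|S_t-xt|<\delta t).
\]
We need a matching lower bound. Copies of a path cannot simply be placed one after another, because each copy would meet atoms emitted by the earlier ones. Instead, we cut the path at vertices of its convex minorant, turn the pieces into flights, and arrange the copies of these flights in order of increasing slope.

\begin{lem}\label{cut}
Let $I(x)<\infty$ and $\eps>0$. There are slopes $s_0<\dots<s_{J-1}$ and a constant $b'$ with the following property. For arbitrarily large $t$, one can find $y_-,y_+\ge0$, a set $\J\subset\{0,\dots,J-1\}$ and numbers $n_j,e_j\ge0$, $j\in\J$, such that
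\begin{gather}
\Big|\sum_{\J}n_j-t\Big|+\Big|\sum_{\J}s_jn_j-y_-+y_+-xt\Big|+\sum_{\J}(1+|s_j|)e_j\le\eps t,\label{cut1}\\
e^{-\rho y_--Mgy_+/\theta}\prod_{\J}\int_{s_j}^{s_j+b'}(w-s_j)\,\PP_w(n_j\le\tau_{s_j}\le n_j+e_j)\,dw\ \ge\ e^{-(I(x)+\eps)t}.\label{cut2}
\end{gather}
\end{lem}

\begin{proof}
Take $G_t$ and $B$ from Lemma \ref{good} with $L=I(x)+2$. We choose, in this order, the two exponents in Lemma \ref{hit} close to $\rho$ and $Mg/\theta$, a large $K$, a small $\delta=2K/J$ with $J$ an integer, and a large $t$. In this proof, $o(t)$ denotes a quantity whose ratio to $t$ can be made arbitrarily small by these choices. We take $t$ along a sequence for which
\begin{equation}\label{start}
\PP(|S_t-xt|<\eps t/2,\ G_t)\ge e^{-I(x)t-o(t)}.
\end{equation}

\emph{Step 1: cutting.} For $0\le j\le J$, let $\sigma_j=-K+j\delta$ and $s_j=\sigma_j-\delta$, and let $t_j$ be the last $\sigma_j$-record in $[0,t]$. Then $t_0\le\dots\le t_J$. If $t_j<t$, a $\sigma_j$-flight starts at $t_j$ and lasts beyond $t$. Hence
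\[
\sigma_j(t_{j+1}-t_j)\le S_{t_{j+1}}-S_{t_j}\le\sigma_{j+1}(t_{j+1}-t_j),\qquad S_{t_0}\le-Kt_0,\qquad S_t-S_{t_J}\ge K(t-t_J).
\]
In particular, $t_0+(t-t_J)\le3Bt/K$ on $G_t$. The integers
\[
y_-=\lfloor-S_{t_0}\rfloor,\qquad y_+=\lfloor S_t-S_{t_J}\rfloor,\qquad n_j=\lceil t_{j+1}-t_j\rceil-1
\]
have polynomially many possible values on $G_t$. So we can fix their values and keep \eqref{start}. Let $\J=\{j:n_j\ge t^{2/3}\}$. The first two terms in \eqref{cut1} then add up to at most $\eps t/2+o(t)$.

For $j\in\J$, let $E_j$ be the event that $V_0^2\le Bt$ and that $[n_j,n_j+1]$ contains a $\sigma_{j+1}$-record preceding $\tau_{\sigma_j}$. This event is decided at the first such record. On the event we have fixed, the following happen in succession:
\begin{itemize}
\item The piston reaches $-y_-$ within time $(y_-+1)/K$.
\item For each $j\in\J$, a $\sigma_j$-flight starts whose own path satisfies $E_j$. This is decided before the next flight on the list starts.
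\item If $y_+>0$, a $K$-flight starts and rises by $y_+$ within time $(y_++1)/K$.
\end{itemize}
Given the past at any stopping time, the expected number of later $\sigma_j$-launches in $[0,t]$ that are followed by $E_j$ is at most $C_Kt\,\PP(E_j)$. This follows from Lemma \ref{flight} and \eqref{kup}. A flight starting at time $0$ satisfies $E_j$ with probability $\PP(E_j)$. The last item is handled in the same way, using Lemma \ref{hit}(ii) with $s=0$, and the first by Lemma \ref{hit}(i). Successive conditioning yields
\begin{equation}\label{prod}
e^{-\rho y_--Mgy_+/\theta}\prod_{\J}\PP(E_j)\ge e^{-I(x)t-o(t)}.
\end{equation}

\emph{Step 2: moderate initial velocities.} Let $\zeta$ be the first $(\sigma_j+2\delta)$-record in $[n_j,\infty)$, and let
\[
E_j'=\{\sigma_j<V_0\le\sigma_j+b,\ \zeta\le n_j+2,\ \zeta<\tau_{\sigma_j}\}.
\]
Apply Lemma \ref{imit} with $s=\sigma_j$ and $A=E_j$. On the event in that lemma, $S_1\le\sqrt{Bt}+g$, which is much smaller than $\delta n_j$. So the $\sigma_{j+1}$-record of the path started from $Z_1$ is a $(\sigma_j+2\delta)$-record of the whole path, and $E_j'$ holds. Therefore $\PP(E_j')\ge e^{-C_K\sqrt t}\,\PP(E_j)$, and \eqref{prod} holds for $E_j'$ as well. Writing $\PP(E_j')=e^{-c_j}$, we get $\sum_\J c_j\le(I(x)+1)t$.

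\emph{Step 3: landing.} On $E_j'$, every atom hit by time $\zeta$ has crossed the line $\sigma_jr$ by time $n_j+2$. The number of atoms doing so is Poisson with mean at most $C_Kn_j$. It exceeds $N_j=C_K'n_j+c_j+1$ with probability at most $e^{-c_j}/2$, for a suitable $C_K'\ge1$. Discard this part of $E_j'$.

At time $\zeta$, the piston is at most $3\delta(n_j+2)$ above the line $s_jr$. Its velocity, and those of all atoms hit so far, are at most $s_j+3\delta$. Suppose that no fresh atom is hit between $\zeta$ and $\tau_{s_j}$. Then $V$ remains at most $s_j+3\delta$. By Lemma \ref{cross}, it spends time at most $4\sqrt\delta(N_j+1)/g$ above $s_j-\sqrt\delta$. The rest of the time, the piston approaches the line at speed at least $\sqrt\delta$. Hence
\[
n_j\le\tau_{s_j}\le n_j+e_j,\qquad\text{where } e_j=C\sqrt\delta\,N_j .
\]
The fresh lines that would meet this continuation have total intensity at most
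\[
3\rho\delta(n_j+2)+e_j\int(v-s_j)^+F(dv)\le C_Ke_j .
\]
So the continuation has conditional probability at least $e^{-C_Ke_j}$.

On $E_j'$ we have $\delta<V_0-s_j\le b':=b+1$. The $j$th integral in \eqref{cut2} is thus at least $c\,\delta\,\PP(E_j')e^{-C_Ke_j}$. Finally, $\sum_\J e_j\le C_K\sqrt\delta\,(I(x)+1)t$, and $\delta$ is chosen after $K$. This proves \eqref{cut1} and \eqref{cut2}.
\end{proof}

\begin{lem}\label{glue}
Let $I(x_1),I(x_2)<\infty$ and $a_-,a_+\ge0$. Put
\[
x=\frac{x_1+x_2}2-a_-+a_+,\qquad H=\frac{I(x_1)+I(x_2)}2+\rho a_-+\frac{Mg}\theta a_+ .
\]
Then $\liminf_{T\to\infty}T^{-1}\log\PP(|S_T-xT|<\delta T)\ge-H$ for every $\delta>0$.
\end{lem}

\begin{proof}
Fix a small $\eps$ and apply Lemma \ref{cut} to $x_1$ and $x_2$. Let $K$ bound the absolute values of all the slopes, and then fix large times $t^{(1)},t^{(2)}$ provided by that lemma. Form a list containing $p_i=\lfloor T/(2t^{(i)})\rfloor$ copies of each triple $(s_j,n_j,e_j)$ belonging to $x_i$, and sort it by increasing slope. Let
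\[
Y_\pm=p_1y_\pm^{(1)}+p_2y_\pm^{(2)}+a_\pm T .
\]
We require the piston to do three things.

First, it starts with $V_0\in[-K-1,-K]$ and falls to $-Y_-$ without a collision. This takes time $O(\sqrt T)$ and has probability at least $\exp(-\rho Y_--C\sqrt T)$. The piston is then at a record for every slope on the list.

Second, for each triple $(s,n,e)$ in turn, it is launched at slope $s$ as in Lemma \ref{launch}, and makes a flight with duration in $[n,n+e]$. The landing is an $s$-record, and so it is also a record for all later slopes on the list. By Lemmas \ref{flight} and \ref{launch}, each step has conditional probability at least $c$ times the corresponding integral in \eqref{cut2}.

A flight belonging to $x_i$ lands with speed at most $Ct^{(i)}$. The wait for the next launch therefore changes the position by at most $C\log t^{(i)}$, and it lasts at most two units of time. The wait after the free fall changes the position by $O(\log T)$. The constants and the numbers of slopes do not depend on $t^{(i)}$. So, if the $t^{(i)}$ are large, all the waits together contribute at most $\eps T$ to the time, to the position and to the exponent.

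Third, the piston is launched at slope $K$, with velocity in $(K+1,K+1+b]$. We then use Lemma \ref{imit} with $s=K+1$ and the following set $A$: the piston velocity lies in $[w,w+1]$, where $w=\sqrt{2gY_+}+2K+g+3$, and no atom reaches the line $(K+1)r$ before time $w/g+1$. This step has probability at least $\exp(-MgY_+/\theta-C\sqrt T)$. It takes time $O(\sqrt T)$, and throughout its last unit of time the piston has risen by $Y_++O(\sqrt T)$.

Altogether, for large $T$, with probability at least $e^{-(H+3\eps)T}$ the path spends a unit of time in the box $\{|r-T|\le3\eps T,\ |S_r-xT|\le3\eps T\}$. By Fubini's theorem there is a deterministic $T'$ with $|T'-T|\le3\eps T$ and
\[
\PP(|S_{T'}-xT|\le3\eps T)\ge T^{-1}e^{-(H+3\eps)T}.
\]
It remains to correct the time. Let $\lambda=T/T'$. The process $\lambda^2S_{r/\lambda}$ is the piston with density $\rho/\lambda^2$, temperature $\lambda^2\theta$, and the same $M$ and $g$. If $\eps$ is small, its law $\PP'$ satisfies
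\[
\PP'(|S_T-xT|<\delta T)\ge T^{-1}e^{-(H+3\eps)T}.
\]
Apply Lemma \ref{good}(ii) with $L=H+1$ and $\PP''=\PP$, and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ldp}]
Lemma \ref{glue} with $x_1=x_2$ and $a_\pm=0$ shows that $\limsup$ can be replaced by $\liminf$ in the definition of $I$. This gives a weak large deviation principle \cite[Thm.~4.1.11]{DZ}. Lemma \ref{good}(i) gives exponential tightness, so the full principle holds and $I$ is good \cite[Lem.~1.2.18]{DZ}. By \eqref{conc}, $I(u)=0$ and $I(x)>0$ for $x\ne u$.

Lemma \ref{glue} also gives $I(x)\le H$ in general. Taking $x_1=x_2$, we see that $I$ is finite and Lipschitz, with slopes in $[-\rho,Mg/\theta]$. Taking $a_\pm=0$ gives midpoint convexity, and hence convexity. Finally, Lemma \ref{rev} yields
\[
\PP(|S_t+xt|<\delta t)=\EE\big[e^{-\gamma S_t};\ |S_t-xt|<\delta t\big],
\]
which implies \eqref{GC}.
\end{proof}

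\section{The stationary distribution}\label{s:stat}

In this section $\gamma<0$, so $u<0$. Constants are uniform in $s\in(u,u/2]$ unless stated otherwise. The launch density in Lemma \ref{launch} vanishes at $w=s$, whereas the density in \eqref{compare} does not. We first remove this mismatch.

\begin{lem}\label{uniform}
There are $K,C$ such that, for all $s\in(u,u/2]$ and $x\ge0$,
\[
q_s(x)\le C\int_s^{s+K}(w-s)\,\PP_w(\tau_s>x)\,dw .
\]
\end{lem}

\begin{proof}
As in the proof of Lemma \ref{imit}, run the evolution from $\wh Z_0$, and define $X,R,D$ for this evolution and the slope $\bar s=-s>0$. Let $\zeta_y=\inf\{t:D_t=y\}$ and $a=|\gamma|\bar s/2$. Note that $a\ge|\gamma u|/4$. Since $\EE e^{|\gamma|S_t}=1$,
\[
\PP(\zeta_1>t)\le\PP(S_t\ge\bar st-1)\le e^{|\gamma|-2at}.
\]
So $e^{a\zeta_1}$ is integrable.

Condition on the $\sigma$-field $\G$ from that proof, and suppose that $Z_0$ has $s<V_0\le s+b$. Then $0<X_0\le b$. In the clock $R$, flights longer than $n$ have intensity at most $Cq_0(n)$. As $m_0<\infty$, we can fix $n$ such that this is at most $a$. The indicator that no such flight has occurred, multiplied by the exponential of the integrated intensity, is a martingale. Up to clock time $R_{\zeta_1}$ it is dominated by $e^{a\zeta_1}$. Therefore, for $0<y\le1$,
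\[
\EE\big[e^{a\zeta_y};\ \text{no flight before $\zeta_y$ is longer than }n\mid\G\big]\ge1 .
\]
A flight of duration at most $n$ lands with $X\le gn$. On the record set, $X^2$ grows by at most $2g$ per unit of $D$. So on the event above, $X_{\zeta_y}\le K:=((b\vee gn)^2+2g)^{1/2}$. We integrate over $y\in(0,1)$ and substitute $dy=X_t\,dR_t$, to get
\begin{equation}\label{flux}
\int_0^\infty e^{at}\,\EE\big[H_t(\wh Z_0)\mid\G\big]\,dt\ge1,\qquad H_t=X_t\,\one\{t\in\R_{\bar s},\ D_t\le1,\ 0\le X_t\le K\}.
\end{equation}

If $H_t(\wh Z_t)>0$ then, in terms of the original evolution,
\[
H_t(\wh Z_t)=V_0-s\le K,\qquad S_r\ge sr\ \text{ for }r\le t,\qquad S_t\le st+1 .
\]
In particular, $e^{-\gamma S_t}\le e^{|\gamma|-2at}$. Also $\tau_s>t$, a.s., because a landing is a.s.\ not a launch. Let $A=\{V_0\le s+b,\ \tau_s>x\}$, which is $\G$-measurable. If in addition $Z_t\in A$, then $\tau_s>x$. By \eqref{flux} and Lemma \ref{rev},
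\begin{align*}
\PP(A)&\le\int_0^\infty e^{at}\,\EE\big[\one_A(Z_t)H_t(\wh Z_t)e^{-\gamma S_t}\big]\,dt\\
&\le a^{-1}e^{|\gamma|}\,\EE\big[V_0-s;\ s<V_0\le s+K,\ \tau_s>x\big].
\end{align*}
Together with \eqref{compare}, this proves the lemma.
\end{proof}

Let $\omega_s$ be the probability measure proportional to $(w-s)\,dw$ on $(s,s+K)$, and let $\mu_s=\EE_{\omega_s}\tau_s$. By Lemma \ref{uniform}, $\mu_s$ and $m_s$ are comparable.

Divide $[\tau_s,\infty)$ into \emph{$s$-blocks} at the landings of $s$-flights. Each block consists of a wait on $\R_s$ followed by one flight. Conditionally on the past at the beginning of a block, the following hold.
\begin{itemize}
\item[(a)] The block has mean length at most $C\mu_s$. For fixed $s$, its length has a uniformly exponential tail. Indeed, the wait has an exponential tail by repeated use of Lemma \ref{launch}. By \eqref{kup}, the flight is then longer than $x$ with probability at most $Cq_s(x)$.
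\item[(b)] The law of the launch velocity is at least $c_0\omega_s$, by Lemma \ref{launch}. Attach independent uniform variables to the atoms, and reveal each at the first collision. With their help we can \emph{mark} flights at their launches, in such a way that the flight is marked with probability $c_0$ and, if marked, has law $\PP_{\omega_s}$.
\end{itemize}
Thus marked flights have a fixed law and fill a fraction of time that is bounded below uniformly in $s$. By using many slopes, we will fill almost all of the time axis with them.

\begin{proof}[Proof of Theorem \ref{t:stat}]
We may assume that $0\le\varphi\le1$. Write $\varphi_r=\varphi((V_{r+h})_{0\le h\le L})$ and
\[
p_s=\frac1{\mu_s}\,\EE_{\omega_s}\int_0^{(\tau_s-L)^+}\varphi_r\,dr\in[0,1].
\]
Let $p$ be a limit point of $p_s$ as $s\downarrow u$. We will show that $t^{-1}\int_0^t\varphi_r\,dr\to p$. The asymptotic statements below hold a.s., by (a), (b) and the strong law for martingale differences with bounded second moments.

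Fix an integer $n$ and let $\eps=n^{-2}$. Choose successively $s_1>\dots>s_n$ in $(u,u/2]$ so that
\[
|p_{s_i}-p|+L/\mu_{s_i}\le\eps .
\]
Call an $s_i$-block exceptional if it contains an endpoint of an $s_j$-flight for some $j>i$. We can also arrange that the union of the exceptional $s_i$-blocks has upper density at most $\eps$. To see this, note that the $s_i$-blocks longer than a large constant $\ell$ have upper density at most $\eps/2$. The shorter exceptional ones have upper density at most $Cn\ell/m_{s_{i+1}}$. By \eqref{blow}, this is small if $s_{i+1}$ is close to $u$.

Let $U_{n+1}=[0,\infty)$. For $i=n,\dots,1$, select the $s_i$-blocks that begin in $U_{i+1}$. Let $A_i$ be the union of their marked flights, taken as half-open intervals, and put $U_i=U_{i+1}\setminus A_i$. Whether a block is selected is known at its beginning.

Write $|\cdot|_t$ for Lebesgue measure in $[0,t]$. If $N$ selected $s_i$-blocks begin before $t$, then their total length is at most $C\mu_{s_i}N+o(t)$, while
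\[
|A_i|_t=c_0\mu_{s_i}N+o(t),\qquad\Big|\int_{A_i\cap[0,t]}(\varphi_r-p)\,dr\Big|\le\eps t+o(t).
\]
A block that is not exceptional lies either inside $U_{i+1}$ or outside it. Hence
\[
|U_{i+1}|_t\le C\mu_{s_i}N+\eps t+o(t),\qquad|A_i\setminus U_{i+1}|_t\le\eps t+o(t).
\]
It follows that $|U_i|_t\le(1-c)|U_{i+1}|_t+2\eps t+o(t)$, with $c\in(0,1)$ independent of $i$ and $n$. The sets $U_1$ and $A_i\cap U_{i+1}$, $1\le i\le n$, partition $[0,\infty)$. Therefore
\[
\limsup_{t\to\infty}\Big|\frac1t\int_0^t\varphi_r\,dr-p\Big|\le(1-c)^n+4n\eps=(1-c)^n+\frac4n .
\]
Letting $n\to\infty$ proves convergence to the constant $p$.

Now take expectations. For each $L$, the time-averaged laws of $(V_{r+h})_{0\le h\le L}$ converge on every measurable set. By the Vitali--Hahn--Saks theorem, the limit is a probability measure. These limits are consistent in $L$ and shift invariant, so they define a stationary process $V^*$.

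To find its mean, fix $s\in(u,u/2]$. A flight begins with $V>s$ and ends with $V\le s$, and $V$ decreases at rate at most $g$. So on every block but the first, $|V-s|$ is at most $g$ times the combined length of that block and the previous one. By (a), $\int_0^tV_r^2\,dr=O(t)$, a.s. We may therefore pass from truncations of $V$ to $V$ itself, and conclude that $\EE V_0^*=\lim_{t\to\infty}S_t/t=u$.
\end{proof}

\end{document}
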